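\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=27mm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathcal F}
\newcommand{\B}{\mathcal B}
\newcommand{\Pol}{\mathcal P}
\newcommand{\dA}{\,dA}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\av}{av}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Nearly invariant subspaces of Fock space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
A closed subspace of the Fock space is nearly invariant if its elements
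have no common zero and their zeros can be divided out inside it. We
determine all such subspaces. Those of finite dimension consist of a
Gaussian times the polynomials of bounded degree. Up to a rotation, the
others are the Bargmann transforms of $L^2(I)$, where $I$ is an interval,
and of $e^{iP}H^2$, where $P$ is a real cubic with positive leading
coefficient. A subharmonic comparison principle attaches to each subspace
a global solution of the obstacle problem, and the conic bounding its zero
set identifies the subspace. We also prove that a nearly invariant subspace
of any Fock-type space is generated by one function. This answers a question
of Aleman, Baranov, Belov and Hedenmalm.
\end{abstract}
\maketitle

\section{Introduction}

Let $\F$ be the Fock space, consisting of the entire functions with finite
norm
\[
 \|f\|^2=\frac1\pi\int_\C|f(z)|^2e^{-|z|^2}\dA(z).
\]
Its basic theory can be found in \cite{Zhu}. More generally, let
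$1\le p<\infty$, and let $W$ be a measurable weight that is bounded above
and away from zero on compact sets. The \emph{Fock-type space} $\F_W^p$
consists of the entire functions in $L^p(W\dA)$.

We call a closed subspace $M$ of such a space \emph{nearly invariant} if
its elements have no common zero and
\begin{equation}\label{eq-division}
 f\in M,\quad f(w)=0\quad\Longrightarrow\quad \frac{f}{z-w}\in M .
\end{equation}
It is enough to have \eqref{eq-division} for one point $w$
\cite[Section~1.1]{ABBH}. There is a standard source of examples. Let
$G\not\equiv0$ be an entire function with a zero $\lambda$ such that
$G/(z-\lambda)\in\F_W^p$, and put
\[
 M_G=\overline{\{Gr:\ r\text{ rational},\ r(\infty)=0,\ Gr\text{ entire}\}}.
\]
If the zeros of $G$ are simple, this is the closed span of the functions
$G/(z-\lambda)$ with $G(\lambda)=0$. We consider two questions. What are
the nearly invariant subspaces of $\F$? Does every nearly invariant
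subspace of a Fock-type space have the form $M_G$?

In the Hardy space, nearly invariant subspaces were described by Hitt
\cite{Hitt} and Sarason \cite{Sarason}. In de Branges spaces their
structure rests on the ordering theorem \cite{dB}; see Malman
\cite{Malman}. Aleman, Baranov, Belov and Hedenmalm \cite{ABBH} studied
them in Fock-type spaces. They proved that these subspaces are totally
ordered when all elements of the space have zero exponential type. For
$W=e^{-a|z|^\alpha}$ with $\alpha<1$, the proper ones are then the spaces
$\Pol_n$ of polynomials of degree at most $n$. For $\alpha\ge1$ they showed
that the ordering fails, and constructed proper subspaces of infinite
dimension, using the Bargmann transform in the case of $\F$. They also
described the subspaces with sufficient rotational symmetry. Their paper
gives no general description for $\alpha\ge1$, and it poses the second
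question above as an open problem for the weights $e^{-a|z|^\alpha}$.

The Bargmann transform is the unitary map $\B\colon L^2(\R)\to\F$ given by
\[
 \B\psi(z)=\pi^{-1/4}\int_\R\psi(x)e^{-z^2/2+\sqrt2xz-x^2/2}\,dx.
\]
Put $R_\theta f(z)=f(e^{i\theta}z)$. Let $H^2$ be the space of
$\chi\in L^2(\R)$ whose Fourier transform
$\widehat\chi(t)=(2\pi)^{-1/2}\int\chi(x)e^{-itx}dx$ vanishes for $t<0$.
Our main result answers the first question.

\begin{theorem}\label{thm-main}
The nearly invariant subspaces of $\F$ are exactly the following.
\begin{enumerate}
\item[\rm(i)] $e^{\beta z^2+\gamma z}\Pol_n$, where $|\beta|<1/2$,
$\gamma\in\C$ and $n\ge0$.
\item[\rm(ii)] $R_\theta\B L^2(I)$, where $\theta\in\R$ and $I\subset\R$ is
a closed interval of positive length, bounded or not.
\item[\rm(iii)] $R_\theta\B(e^{iP}H^2)$, where $\theta\in\R$ and $P$ is a
real polynomial of degree three with positive leading coefficient.
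\end{enumerate}
\end{theorem}

The space $e^{iP}H^2$ is a spectral subspace of $-i\,d/dx-P'(x)$, which the
Fourier transform turns into an operator of Airy type. We have not seen
family (iii) singled out before. In the proof, family (ii) corresponds to
strips, half-planes and the plane, and family (iii) to parabolas. In
particular, a proper subspace fills at most half of the plane, which gives a
completeness criterion. Write $n_G(t)$ for the number of zeros of $G$ in
$|z|<t$.

\begin{corollary}\label{cor-density}
If $0\ne G\in\F$ and
$\displaystyle\limsup_{r\to\infty}\frac1{r^2}\int_1^r\frac{n_G(t)}t\,dt>\frac14$,
then $M_G=\F$.
\end{corollary}

For a lattice of critical density the upper limit is $1/2$. Belov
\cite{Belov} proved that $M_G=\F$ when the reproducing kernels at the zeros
of $G$ form a complete and minimal system.

The second question has a positive answer for every weight and exponent,
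provided that the generator may carry one extra linear factor.

\begin{theorem}\label{thm-generator}
Every nearly invariant subspace $M$ of a Fock-type space $\F_W^p$ equals
$M_{zG}$ for some $G\in M$. In $\F$, every nearly invariant subspace equals
$M_G$ for some $G\in\F$.
\end{theorem}

The problem in \cite{ABBH} asks for a generator in the space itself.
Remark~\ref{rem-factor} shows that this can fail for $\alpha=5$, already in
dimension one, so the factor $z$ cannot be dropped in general.

Our method has points in common with the work of Hou and Zhao \cite{HZ} on the
Newman--Shapiro problem. Building on Belov and Borichev \cite{BB}, they use
Cauchy transforms to pass from an annihilating vector to an entire function.
They control that function by comparing a subharmonic $u\ge0$ with a
function whose Laplacian on $\{u>0\}$ is at least that of the weight. In our
normalization, their comparison principle \cite[Lemma~4.1]{HZ} implies that
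\begin{equation}\label{eq-obstacle}
 u\ge0,\qquad \Delta u=2\cdot\mathbf 1_{\{u>0\}}\quad\text{in }\C
\end{equation}
has no nonzero solution with $u\le\beta|z|^2+b$ and $\beta<1/2$. We show that
a nearly invariant subspace leads to the same configuration, but with no
margin in the growth. Then \eqref{eq-obstacle} does have nonzero solutions,
and Sakai's classification \cite{Sakai} takes the place of their lemma.

Section~\ref{sec-main} introduces the auxiliary entire function, which in
this setting goes back to de Branges and also appears in \cite{ABBH}. It
then proves Theorem~\ref{thm-main} by matching each solution of
\eqref{eq-obstacle} with a translate of a model subspace. The solution
attached to a subspace is constructed in Section~\ref{sec-comparison}.
There we compare a Bergman kernel with a subharmonic envelope through $L^2$
estimates, a device familiar from the study of weighted polynomials
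\cite{Berman}. Section~\ref{sec-generators} treats generators.

We write $D(z,r)$ for an open disk and $\av_R F$ for the area mean of $F$
over $D(0,R)$. Constants denoted by $C$ may differ between formulas.

\section{Preliminaries}

\subsection{Division and majorants}

\begin{lemma}\label{lem-basic}
Let $M$ be a nearly invariant subspace of a Fock-type space.
\begin{enumerate}
\item[\rm(i)] If $\dim M\ge m$, then $M$ contains functions vanishing at $0$
to each of the exact orders $0,1,\dots,m-1$. So every Taylor polynomial of
degree less than $m$ is attained by an element of their span.
\item[\rm(ii)] If $M\subset\F$ has finite dimension, then it belongs to
family {\rm(i)} of Theorem~\ref{thm-main}.
\end{enumerate}
Moreover, each space $M_G$ is nearly invariant.
\end{lemma}

\begin{proof}
Some nonzero element of $M$ vanishes at $0$ to order at least $m-1$.
Repeated division by $z$ gives (i).

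If $\dim M=n+1$, then $M$ contains a function $z^nE$ with $E(0)\ne0$. Hence
$M=E\Pol_n$, and $E$ has no zeros. The estimate
\begin{equation}\label{eq-eval}
 |f(z)|\le\|f\|e^{|z|^2/2},\qquad f\in\F,
\end{equation}
and Hadamard's theorem give $E=ce^{\beta z^2+\gamma z}$. This function lies
in $\F$ exactly when $|\beta|<1/2$, which proves (ii).

The functions $Gr$ that define $M_G$ have no common zero and satisfy
\eqref{eq-division}. Suppose that such functions $f_n$ converge to $f$ and
that $f(w)=0$. Subtracting multiples of a fixed one that does not vanish at
$w$, we may assume that $f_n(w)=0$. Division by $z-w$ is bounded on the
functions vanishing at $w$, so $f/(z-w)\in M_G$.
\end{proof}

For a nearly invariant subspace $M\subset\F$, put
\[
 k_M(w)=\sup\{|f(w)|:f\in M,\ \|f\|\le1\},\qquad
 q_M(w)=k_M(w)e^{-|w|^2/2}.
\]
The number $k_M(w)$ is the norm of the projection of $e^{\overline wz}$ onto
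$M$. Thus the supremum is attained, $k_M$ is positive and continuous,
$\log k_M$ is subharmonic, and $q_M\le1$.

\subsection{Cauchy transforms}

A continuous functional on $\F_W^p$ can be written as $\Psi(f)=\int f\,d\nu$,
where $d\nu=gW\dA$ and $g$ lies in the dual of $L^p(W\dA)$. For
$f\in\F_W^p$ the measure $f\nu$ is finite. We define
\[
 C_f(w)=\int_\C\frac{f(\zeta)\,d\nu(\zeta)}{w-\zeta},\qquad
 E_f(w)=wC_f(w)-\Psi(f)=\int_\C\frac{\zeta f(\zeta)\,d\nu(\zeta)}{w-\zeta}.
\]
The integrals converge absolutely for almost every $w$. When the space is
$\F$ and $\Psi=\langle\cdot,h\rangle$, we take
$d\nu=\pi^{-1}\overline he^{-|\zeta|^2}\dA$.

\begin{lemma}\label{lem-cauchy}
We have $\av_R|E_f|\to0$ as $R\to\infty$. In the case of $\F$, the integral
$C_f(w)$ converges absolutely for every $w$, and
$|C_f(w)|\le3\|f\|\|h\|$.
\end{lemma}

\begin{proof}
The mean of $|\zeta|/|w-\zeta|$ over $w\in D(0,R)$ is at most $2|\zeta|/R$,
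and it is at most $2$ if $|\zeta|>2R$. So it is bounded by $4$ and tends to
zero for each $\zeta$. The first claim follows by dominated convergence.

In $\F$, the measure $f\nu$ has total variation at most $\|f\|\|h\|$. By
\eqref{eq-eval}, its density is at most $\|f\|\|h\|/\pi$ in modulus. Split
the integral at $|\zeta-w|=1$ to obtain the second claim.
\end{proof}

\subsection{Extension and global solutions}

We use two published theorems. The first is the Ohsawa--Takegoshi theorem
\cite{OT} for extension from one point of the plane.

\begin{theorem}\label{thm-OT}
There is an absolute constant $C$ with the following property. If $\psi$ is
subharmonic on $\C$ and $\psi(w)>-\infty$, then some entire function $\phi$
satisfies $\phi(w)=e^{\psi(w)}$ and
\[
 \int_\C\frac{|\phi(z)|^2e^{-2\psi(z)}}{(1+|z-w|^2)^2}\dA(z)\le C .
\]
\end{theorem}

A continuous function $u$ satisfying \eqref{eq-obstacle} in the sense of
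distributions is called a \emph{global solution}. Its \emph{coincidence set}
is $K_u=\{u=0\}$. In the next statement the convexity is due to Caffarelli
\cite{Caffarelli} and the list to Sakai \cite{Sakai}; see also \cite{EFW}.

\begin{theorem}\label{thm-Sakai}
The coincidence set of a global solution is convex. If it has an interior
point, then it is the plane, a half-plane, a strip, or the convex region
bounded by an ellipse or a parabola.
\end{theorem}

Two global solutions with the same coincidence set differ by a harmonic
function. If that set has an interior point, they are therefore equal. Also,
if the closure of $D(z,r)$ misses $K_u$, then the mean of $u$ over its
boundary is $u(z)+r^2/2$. Hence
\begin{equation}\label{eq-nondeg}
 \max_{\partial D(z,r)}u\ge r^2/2 .
\end{equation}

We say that a global solution $u$ is \emph{associated} with a nearly
invariant subspace $M\subset\F$ if
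\begin{equation}\label{eq-associated}
 \log q_M(z)=-u(z)+O\bigl(\log(2+|z|)\bigr),\qquad z\in\C .
\end{equation}

\section{Proof of the main theorem}\label{sec-main}

\subsection{The auxiliary entire function}

\begin{lemma}\label{lem-S}
Let $M$ be a nearly invariant subspace of $\F_W^p$, let $\Psi$ annihilate
$M$, and let $\phi\in\F_W^p$. There is an entire function $S$ such that
\begin{equation}\label{eq-S}
 wS(w)+\Psi(\phi)=\frac{\phi(w)}{f(w)}\,wC_f(w)-E_\phi(w)
\end{equation}
whenever $f\in M$, $f(w)\ne0$, and the integrals converge absolutely.
\end{lemma}

\begin{proof}
Given $w$, choose $f\in M$ with $f(w)\ne0$ and set
\[
 S(w)=\int_\C\frac{\phi(\zeta)-\phi(w)f(\zeta)/f(w)}{\zeta-w}\,d\nu(\zeta).
\]
If $f$ is replaced by another such function $g$, the integrand changes by a
multiple of
\[
 \frac{f(\zeta)/f(w)-g(\zeta)/g(w)}{\zeta-w}.
\]
This function of $\zeta$ lies in $M$, so $S(w)$ does not depend on $f$.

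For fixed $f$, the integrand is holomorphic in $w$ on $\{f\ne0\}$. Locally in
$w$, it is bounded for $\zeta$ in a large disk and is at most
$C(|\phi(\zeta)|+|f(\zeta)|)$ outside that disk. Since $M$ has no common
zeros, $S$ is entire. Splitting the integral gives
$S=(\phi/f)C_f-C_\phi$, and \eqref{eq-S} follows.
\end{proof}

\begin{proposition}\label{prop-member}
Let $M\subset\F$ be nearly invariant. If $\phi$ is entire and
$\phi/k_M\in L^2(\C)$, then $\phi\in M$.
\end{proposition}

\begin{proof}
Since $q_M\le1$, we have $\phi\in\F$. Let $h\perp M$ and
$\Psi=\langle\cdot,h\rangle$. For each $w$, use \eqref{eq-S} with a unit
vector $f\in M$ such that $|f(w)|=k_M(w)$. By Lemma~\ref{lem-cauchy},
\[
 |wS(w)+\Psi(\phi)|\le3\|h\|\frac{|w\phi(w)|}{k_M(w)}+|E_\phi(w)|.
\]
The left side is subharmonic and equals $|\Psi(\phi)|$ at $w=0$. Averaging
over $D(0,R)$ and using Cauchy--Schwarz, we get
\[
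 |\Psi(\phi)|\le3\|h\|\left(\frac1\pi\int_{D(0,R)}\frac{|w|^2}{R^2}
 \frac{|\phi(w)|^2}{k_M(w)^2}\dA(w)\right)^{1/2}+\av_R|E_\phi| .
\]
Both terms tend to zero as $R\to\infty$. Thus $\langle\phi,h\rangle=0$ for
every $h\perp M$.
\end{proof}

\subsection{The model subspaces}

We call the subspaces in families (ii) and (iii) \emph{models}. On the
Schwartz class, $\B$ carries $(x-\partial_x)/\sqrt2$ to multiplication by $z$
and $(x+\partial_x)/\sqrt2$ to differentiation. Comparing Taylor coefficients
shows that
\begin{equation}\label{eq-adjoint}
 \langle z^mf,h\rangle=\langle f,h^{(m)}\rangle
 \qquad\text{if }z^mf,\ h^{(m)}\in\F .
\end{equation}
Introduce real coordinates $(s,\xi)$ by $z=(s-i\xi)/\sqrt2$, and put
$g_{s,\xi}(x)=\pi^{-1/4}e^{-(x-s)^2/2+i\xi x}$. Completing the square gives
$|\B\psi(z)|e^{-|z|^2/2}=|\langle\psi,g_{s,\xi}\rangle|$. If $M=\B L$ and
$\Pi_L$ is the orthogonal projection onto $L$, it follows that
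\begin{equation}\label{eq-q}
 q_M(z)=\|\Pi_Lg_{s,\xi}\|_{L^2(\R)} .
\end{equation}

\begin{lemma}\label{lem-models}
Every model $M$ is nearly invariant. Each of $M$ and $M^\perp$ has a dense
linear subspace that is invariant under multiplication by $z$ and under
differentiation.
\end{lemma}

\begin{proof}
Rotations preserve these properties, so let $M=\B L$ with $L=L^2(I)$ or
$L=e^{iP}H^2$.

For $L=L^2(I)$, the dense subspaces come from the smooth functions with
compact support in the interior of $I$, respectively in $\R\setminus I$. For
$L=e^{iP}H^2$, they come from the functions $e^{iP}\chi$ with
$\widehat\chi\in C_c^\infty(0,\infty)$, respectively
$\widehat\chi\in C_c^\infty(-\infty,0)$. All four classes consist of Schwartz
functions and are invariant under $x$ and $\partial_x$.

The function $g_{s,\xi}$ has no zeros, and the Fourier transform of
$e^{-iP}g_{s,\xi}$ is a nonzero entire function. So \eqref{eq-q} is positive
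in both cases, and $M$ has no common zeros.

Suppose that $\psi\in L$ and $\B\psi(w)=0$, and write
$\B\psi=(z-w)\B\psi_1$ with $\psi_1\in L^2(\R)$. By \eqref{eq-adjoint},
\begin{equation}\label{eq-ode}
 (x-\partial_x-\sqrt2w)\psi_1=\sqrt2\,\psi
\end{equation}
as tempered distributions. We must show that $\psi_1\in L$.

Let $L=L^2(I)$. Each component of $\R\setminus I$ is a half-line, on which
$\psi_1$ is a multiple of $e^{x^2/2-\sqrt2wx}$. As $\psi_1\in L^2$, it
vanishes there.

Let $L=e^{iP}H^2$ and $P'(x)=3cx^2+2bx+a$, where $c>0$. By \eqref{eq-ode},
the Fourier transform $y$ of $e^{-iP}\psi_1$ satisfies
\[
 3cy''+(1-2ib)y'-(t+a-i\sqrt2w)y=0,\qquad t<0 .
\]
Put $\mu=(1-2ib)/(6c)$ and $\eta=e^{\mu t}y$. Then
$3c\eta''=(t+a-i\sqrt2w+3c\mu^2)\eta$. It suffices to treat one point $w$,
and we choose it so that this is the Airy equation $3c\eta''=t\eta$. As
$t\to-\infty$, its nonzero solutions oscillate with amplitude of order
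$|t|^{-1/4}$, so they are not in $L^2(-\infty,0)$. But $|\eta|\le|y|$ for
$t<0$. Hence $y=0$ there, and $\psi_1\in L$.
\end{proof}

\begin{lemma}\label{lem-match}
Let $M\subset\F$ be nearly invariant and let $M'$ be a model. If the same
global solution is associated with both, then $M=M'$.
\end{lemma}

\begin{proof}
By \eqref{eq-associated}, there is an integer $N\ge0$ such that both
$k_M/k_{M'}$ and $k_{M'}/k_M$ are at most $C(1+|z|)^N$. Put $m=N+2$.

Let $f$ belong to the dense subspace of $M'$ from Lemma~\ref{lem-models}.
Since $f$ and $z^mf$ lie in $M'$,
\[
 |f|\le C(1+|z|)^{-m}k_{M'}\le C(1+|z|)^{-2}k_M .
\]
Proposition~\ref{prop-member} gives $f\in M$. Hence $M'\subset M$.

Conversely, let $f\in M$. By Lemma~\ref{lem-basic}(i), there are $g\in M'$
and an entire function $f_1$ with $f-g=z^mf_1$. Then
$|f_1|\le C(1+|z|)^{-2}k_{M'}$, so $f_1\in M'$ by
Proposition~\ref{prop-member}. For $h$ in the dense subspace of $M'^\perp$,
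\eqref{eq-adjoint} gives
\[
 \langle f,h\rangle=\langle z^mf_1,h\rangle=\langle f_1,h^{(m)}\rangle=0.
\]
Thus $f\in M'$.
\end{proof}

\subsection{Translation and the coincidence set}

The next proposition is proved in Section~\ref{sec-comparison}. Of the
results in the present section, that proof uses only
Proposition~\ref{prop-member}.

\begin{proposition}\label{prop-obstacle}
Every nearly invariant subspace of $\F$ of infinite dimension has an
associated global solution. Its coincidence set is the plane, a half-plane, a
strip, or the convex region bounded by a parabola.
\end{proposition}

We now check that the models produce all these sets.

\begin{lemma}\label{lem-realize}
Each set listed in Proposition~\ref{prop-obstacle} is the coincidence set of
a global solution associated with some model.
\end{lemma}

\begin{proof}
After a rotation, the set is either $\{s\in I\}$ for an interval $I$, or
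$\{\xi\ge3cs^2+As+B\}$ with $c>0$.

In the first case take $M=\B L^2(I)$ and put $d=\dist(s,I)$. By \eqref{eq-q},
\[
 q_M^2=\pi^{-1/2}\int_Ie^{-(x-s)^2}dx,\qquad\text{so}\qquad
 \frac{e^{-d^2}}{C(1+d)}\le q_M^2\le e^{-d^2}.
\]
The function $u=d^2/2$ is a global solution, because
$s=\sqrt2\operatorname{Re}z$. It is associated with $M$ and has the required
coincidence set.

In the second case, begin with $M=\B(e^{icx^3}H^2)$. Put $\delta=\xi-3cs^2$
and
\[
 \omega_s(y)=\pi^{-1/4}e^{-y^2/2-3icsy^2-icy^3}.
\]
For $x=s+y$, the function $e^{-icx^3}g_{s,\xi}(x)$ is a unimodular constant
times $e^{i\delta y}\omega_s(y)$. Hence \eqref{eq-q} becomes
\[
 q_M^2=\int_{-\delta}^\infty|\widehat{\omega_s}(t)|^2\,dt .
\]
We have $\|\omega_s\|_2=1$ and $\|\omega_s^{(j)}\|_2\le C_j(1+|s|)^j$ for
every $j$. Chebyshev's inequality therefore gives
\begin{equation}\label{eq-chebyshev}
 q_M\le C_j\Bigl(\frac{1+|s|}{|\delta|}\Bigr)^j\quad(\delta<0),\qquad
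 1-q_M^2\le C\Bigl(\frac{1+|s|}{\delta}\Bigr)^2\quad(\delta>0).
\end{equation}
Let $u$ be a global solution associated with $M$, as provided by
Proposition~\ref{prop-obstacle}.

Suppose that $0<\kappa<3c$. On the curve $\xi=\kappa s^2$, the first bound in
\eqref{eq-chebyshev} shows that $q_M$ decays faster than any power of $|z|$.
By \eqref{eq-associated}, all distant points of this curve lie outside $K_u$.

Suppose that $\kappa>3c$, and choose $\kappa'\in(3c,\kappa)$. For large
$|s|$, the closed disk of radius $|s|^{1/2}$ about the point $(s,\kappa s^2)$
lies in the region $\xi\ge\kappa's^2$. By the second bound in
\eqref{eq-chebyshev}, $q_M\ge1/2$ on this disk, so $u=O(\log|s|)$ there. By
\eqref{eq-nondeg}, the disk meets $K_u$. Thus $K_u$ contains sequences with
$\xi/s^2\to\kappa$, both as $s\to+\infty$ and as $s\to-\infty$.

It follows that the closed convex set $K_u$ contains a ray in the positive
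$\xi$-direction, and that $s$ is unbounded above and below on it. It is not
the plane. Among the sets in Proposition~\ref{prop-obstacle}, this leaves
only
\[
 K_u=\{\xi\ge c's^2+A's+B'\},\qquad c'\ge0 .
\]
The last two paragraphs give $c'\ge\kappa$ for $0<\kappa<3c$ and
$c'\le\kappa$ for $\kappa>3c$. Hence $c'=3c$.

Finally, the Weyl translation $\psi(x)\mapsto e^{i\xi_0x}\psi(x-s_0)$ carries
$e^{icx^3}H^2$ to $e^{iP}H^2$, where $P(x)=c(x-s_0)^3+\xi_0x$. By
\eqref{eq-q}, it translates $q_M$ by $(s_0,\xi_0)$. The same translate of $u$
is associated with the new model. A suitable choice of $(s_0,\xi_0)$ moves
$K_u$ onto $\{\xi\ge3cs^2+As+B\}$.
\end{proof}

\subsection{The classification}

\begin{proof}[Proof of Theorem~\ref{thm-main}]
The subspaces in family (i) are plainly nearly invariant, and the others are
covered by Lemma~\ref{lem-models}.

Conversely, let $M$ be nearly invariant. If its dimension is finite, apply
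Lemma~\ref{lem-basic}(ii). Otherwise Proposition~\ref{prop-obstacle} gives an
associated global solution $u$. By Lemma~\ref{lem-realize}, some model $M'$
has an associated global solution $u'$ with $K_{u'}=K_u$. This set has
interior points, so $u'=u$. Lemma~\ref{lem-match} now gives $M=M'$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor-density}]
The function $G$ has infinitely many zeros, so $M_G$ has infinite dimension.
Let $u$ be given by Proposition~\ref{prop-obstacle}, and put $v=|z|^2/2-u$.
Then $\Delta v=2\cdot\mathbf 1_{K_u}$. Since $G/(z-\lambda)\in M_G$ for a
zero $\lambda$ of $G$, we have $\log|G|\le v+O(\log(2+|z|))$.

If $K_u\ne\C$, then $K_u$ lies in a half-plane. Jensen's formula for $G$ and
for $v$ gives
\[
 \int_1^r\frac{n_G(t)}t\,dt
 \le\int_0^r\frac{\operatorname{area}(K_u\cap D(0,t))}{\pi t}\,dt+O(\log r)
 \le\frac{r^2}4+O(r),
\]
contrary to the hypothesis. So $u\equiv0$. This solution is also associated
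with the model $\F=\B L^2(\R)$, and Lemma~\ref{lem-match} applies.
\end{proof}

\section{Comparison principle and the obstacle problem}\label{sec-comparison}

\subsection{A comparison principle}

Fix a nearly invariant subspace $M\subset\F$ of infinite dimension. Let
$\mathcal A$ be the family of subharmonic functions $\psi$ on $\C$ such that
\[
 \psi(z)\le|z|^2/2\quad(z\in\C),\qquad \sup_\C\,(\psi-\log k_M)<\infty .
\]
No bound on the supremum is prescribed. The next lemma replaces it by an
estimate that is uniform over the family.

\begin{lemma}\label{lem-comparison}
There is a constant $C_M$ such that every $\psi\in\mathcal A$ satisfies
\[
 \psi(w)\le\log k_M(w)+4\log(1+|w|)+C_M,\qquad w\in\C .
\]
\end{lemma}

\begin{proof}
In this proof, $C$ depends only on $M$. Let $\psi(w)>-\infty$ and take $\phi$
from Theorem~\ref{thm-OT}. Since $1+|z-w|^2\le2(1+|z|^2)(1+|w|^2)$,
\begin{equation}\label{eq-phi}
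 \int_\C\frac{|\phi(z)|^2e^{-2\psi(z)}}{(1+|z|^2)^2}\dA(z)\le C(1+|w|)^4 .
\end{equation}
This remains true with $e^{-|z|^2}$ in place of $e^{-2\psi(z)}$. In
particular, $|\phi|\le C(1+|w|)^2$ on the closed unit disk.

By Lemma~\ref{lem-basic}(i) with $m=2$, there is $f\in M$ with
$\|f\|\le C(1+|w|)^2$ for which
\[
 \phi_1=\frac{\phi-f}{z^2}
\]
is entire. We estimate $\phi_1$ by \eqref{eq-phi} outside the unit disk and
by the maximum principle inside it. This gives $\|\phi_1\|\le C(1+|w|)^2$.

Next, $1/k_M$ is at most a constant multiple of $e^{-\psi}$, with a constant
that may depend on $\psi$. So \eqref{eq-phi} shows that $\phi/(z^2k_M)$ is
square integrable on $|z|>1$. The same holds for $f/(z^2k_M)$, because
$|f|\le\|f\|k_M$. Hence $\phi_1/k_M\in L^2(\C)$, and
Proposition~\ref{prop-member} gives $\phi_1\in M$. Therefore
\[
 e^{\psi(w)}=|f(w)+w^2\phi_1(w)|
 \le\bigl(\|f\|+|w|^2\|\phi_1\|\bigr)k_M(w)\le C(1+|w|)^4k_M(w).\qedhere
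\]
\end{proof}

\subsection{The associated solution}

\begin{proof}[Proof of Proposition~\ref{prop-obstacle}]
Let $v$ be the upper semicontinuous regularization of
$\sup_{\psi\in\mathcal A}\psi$. It is subharmonic and satisfies
$v\le|z|^2/2$. Since $\log k_M\in\mathcal A$ and $k_M$ is continuous,
Lemma~\ref{lem-comparison} gives
\begin{equation}\label{eq-envelope}
 \log k_M\le v\le\log k_M+4\log(1+|z|)+C_M .
\end{equation}
Put $u=|z|^2/2-v\ge0$. Then \eqref{eq-associated} holds, and we show that $u$
is a global solution.

Suppose that $u(z_0)>0$. By upper semicontinuity of $v$, there is a disk $D$
about $z_0$ with
\[
 \max_{\overline D}v<\min_{\overline D}|z|^2/2 .
\]
The Poisson modification on $D$ of any $\psi\in\mathcal A$ is then still at
most $|z|^2/2$. It is bounded above on $D$ and equals $\psi$ elsewhere, so it
belongs to $\mathcal A$. The family $\mathcal A$ is also closed under taking
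the maximum of two functions. Perron's argument shows that $v$ is harmonic in
$D$.

Consequently $v=|z|^2/2$ on the support of $\Delta v$. By the continuity
principle for potentials \cite[Theorem~3.1.3]{Ransford}, $v$ is continuous.
Thus $u$ is continuous and nonnegative, and $\Delta u=2$ on $\{u>0\}$. The
submean inequality is automatic at the zeros of $u$, so $u$ is subharmonic on
$\C$. As $v$ is subharmonic too, $0\le\Delta u\le2$. It follows that
$u\in W^{2,2}_{\mathrm{loc}}$, and hence $\Delta u=0$ almost everywhere on
$\{u=0\}$. This proves \eqref{eq-obstacle}.

Suppose that $K_u$ has finite area. Since $\Delta v=2\cdot\mathbf 1_{K_u}$,
there is an entire function $Q$ such that
\[
 v(z)=\operatorname{Re}Q(z)
 +\frac1\pi\int_{K_u}\log\frac{|z-\zeta|}{1+|\zeta|}\dA(\zeta)
 \le\operatorname{Re}Q(z)+C\log(1+|z|).
\]
By \eqref{eq-envelope} and Liouville's theorem, the functions $e^{-Q}f$ with
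$f\in M$ are polynomials of bounded degree. This contradicts $\dim M=\infty$.
So $K_u$ is a convex set of infinite area. It has interior points and is not
bounded by an ellipse, and Theorem~\ref{thm-Sakai} completes the proof.
\end{proof}

\section{Generators}\label{sec-generators}

The last proof uses Lemma~\ref{lem-S} with one function $f$ for all points
$w$. We choose that function at random, so that it is not too small on
average.

\begin{proof}[Proof of Theorem~\ref{thm-generator}]
Choose unit vectors $f_1,f_2,\dots$ with dense span in $M$. Let
$\xi_1,\xi_2,\dots$ be independent and uniformly distributed in the unit
disk, and put
\[
 G=\sum_{j\ge1}2^{-j}\xi_jf_j\in M .
\]
If $f_j(w)\ne0$, then $|f_j(w)/G(w)|=2^j/|\xi_j+\zeta|$, where the random
number $\zeta$ is independent of $\xi_j$. The mean of $1/|\xi+\zeta|$ over
$|\xi|<1$ is at most $2$ for every $\zeta$. Hence $\av_R|f_j/G|$ has
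expectation at most $2^{j+1}$ for every $R$. By Fatou's lemma, applied along
integer values of $R$, we can fix $G\not\equiv0$ with
\begin{equation}\label{eq-random}
 \liminf_{R\to\infty}\av_R|f_j/G|<\infty\qquad\text{for all }j .
\end{equation}

The subspace $M_{zG}$ is nearly invariant and contains $G$. By partial
fractions, it is the closed span of $G$ and of the entire functions
$G/(z-\lambda)^k$ with $k\ge1$. In particular, $M_{zG}\subset M$.

Let $\Psi$ annihilate $M_{zG}$. Apply Lemma~\ref{lem-S} to this subspace,
with $\ph{}i=f_j$ and $f=G$. Since $\Psi(G)=0$, we have $wC_G=E_G$, so
\[
 wS(w)+\Psi(f_j)=\frac{f_j(w)}{G(w)}E_G(w)-E_{f_j}(w)
\]
almost everywhere. The square root of the modulus of the left side is
subharmonic. The submean inequality at $0$ and Cauchy--Schwarz give
\[
 |\Psi(f_j)|^{1/2}\le\bigl(\av_R|f_j/G|\bigr)^{1/2}\bigl(\av_R|E_G|\bigr)^{1/2}
 +\bigl(\av_R|E_{f_j}|\bigr)^{1/2}.
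\]
By \eqref{eq-random} and Lemma~\ref{lem-cauchy}, the right side has lower
limit zero. So $\Psi(f_j)=0$ for all $j$, and the Hahn--Banach theorem gives
$M_{zG}=M$.

Now let $M\subset\F$. A subspace in family (i) of Theorem~\ref{thm-main} is
generated by $z^{n+1}e^{\beta z^2+\gamma z}$, which lies in $\F$. Otherwise
$M$ is a model. The function $G$ chosen above then has a zero $\lambda$,
since $\dim M_{zG}>1$, and $M=M_G+\C G$.

Suppose that $f$ and $zf$ lie in $M$. Write $(z-\lambda)f=g+cG$ with
$g\in M_G$. Then $g(\lambda)=0$, so
\[
 f=\frac g{z-\lambda}+\frac{cG}{z-\lambda}\in M_G .
\]
Such functions $f$ are dense in $M$ by Lemma~\ref{lem-models}. Hence
$M_G=M$.
\end{proof}

\begin{remark}\label{rem-factor}
Take $W=e^{-|z|^5}$ and $f=e^{z^5/p}$. The integral of $|f|^pW$ over
$\theta$, with $z=re^{i\theta}$, is comparable to $r^{-5/2}$ for large $r$.
Hence $f\in\F_W^p$, while $zf\notin\F_W^p$. The subspace $\C f$ is nearly
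invariant. If $\C f=M_G$, then $G$ is a nonzero multiple of $(z-\lambda)f$
for some $\lambda$. So this subspace has no generator in $\F_W^p$.
\end{remark}

\end{document}
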